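\documentclass[12pt]{amsart}

\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\PD}{\mathrm{PD}}

\begin{document}

\begin{abstract}
We show that a self-dual Poincar\'e--Einstein $4$-manifold with boundary $S^3$ is homeomorphic to
the ball, whatever the conformal class at infinity. In higher dimensions, a quaternionic K\"ahler
filling of a quaternionic contact sphere homotopic to the standard one is a simply connected
rational homology ball.
\end{abstract}

\title[Self-dual Einstein fillings of the sphere]
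{Self-dual Einstein and quaternionic K\"ahler fillings of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\tableofcontents

\section{Introduction}

A Poincar\'e--Einstein manifold is the interior of a compact manifold with boundary, endowed with a
metric $g$ such that $Ric=-(\dim-1)g$ and $\rho^2g$ extends to a metric up to the boundary, $\rho$
being a boundary defining function. The boundary inherits a conformal class, the conformal infinity.
A basic problem of the subject is to decide which manifolds can fill a given boundary, see \cite{An}.
For the $3$-sphere, the filling is known to be a ball under curvature assumptions: when the Yamabe
constant at infinity is close to that of the round sphere \cite{LQS}, or when it is positive and the
renormalized volume is large \cite{CQY}. The topological restrictions of Witten and Yau \cite{WY}
also require a positive Yamabe constant.

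The self-dual metrics form the best studied class of examples in dimension four. LeBrun \cite{LeB1}
constructed them near any real analytic boundary. Complete ones on the ball were found by Pedersen
\cite{Pe}, LeBrun \cite{LeB3} and Hitchin \cite{Hi1}, and some of them have negative Yamabe constant
at infinity. Biquard \cite{Biq2} determined the nearly round conformal classes on $S^3$ which bound
such a metric on the ball. Rigidity and gap theorems are given in \cite{GMT}. Self-duality by itself
does not bound the topology: Calderbank and Singer \cite{CS} constructed examples with arbitrarily
large second Betti number, whose boundaries are lens spaces. As far as we know, it has remained open
whether the $3$-sphere bounds a self-dual Poincar\'e--Einstein manifold other than a ball.

In dimension $4n+4\ge 8$ the corresponding metrics are quaternionic K\"ahler, and their conformal
infinities are quaternionic contact (QC) structures \cite{Biq1,D}. The QC structures on $S^{4n+3}$
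close to the standard one are filled by balls \cite{Biq2,D}. We know of no result on the topology of
the fillings away from the standard structure.

The aim of this paper is to answer the four-dimensional question (Theorem~\ref{PE}): \emph{every
self-dual Poincar\'e--Einstein manifold with boundary $S^3$ is homeomorphic to the ball}. Nothing is
assumed about the conformal class. As a consequence, Hitchin's $\eta$-invariant obstruction \cite{Hi2}
for metrics on the ball excludes fillings of every topological type (Corollary~\ref{eta}). In higher
dimensions we prove that the filling is simply connected and has the rational homology of a point,
provided the QC structure at infinity is homotopic to the standard one (Theorem~\ref{AQH}). Both
statements follow from a result on compact manifolds with convex boundary (Theorem~\ref{main}).

Our starting point is the contact form $\eta^{\Z}$ on the twistor space $\Z$ of a QC manifold,
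studied by Davidov, Ivanov and Minchev \cite{DIM}. They computed $d\eta^{\Z}$ and proved that the
Reeb flow preserves the twistor CR structure exactly when the torsion tensor $T^0$ vanishes. The Levi
form of this CR structure is indefinite. We carry their computation over to the boundary of a
quaternionic K\"ahler manifold, and find that the Levi form becomes nonnegative when the complex
structure of the twistor fibres is reversed. Hence $\Z$ is a convex boundary for the symplectic form
of Reznikov \cite{Re} on the twistor space of the filling. For the standard sphere $T^0=0$, the Reeb
flow is periodic, and its orbit space is $\CP^{2n+1}\times\CP^1$. Since a contact structure does not
change under deformation, we can attach this orbit space as a divisor at infinity to the twistor space
of an \emph{arbitrary} filling. The lines in the divisor then control the topology of the filling.

The plan of capping off a filling and sweeping it out by rational curves is that of the
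Eliashberg--Floer--McDuff theorem \cite{McD}. Kwon and Zehmisch \cite{KZ} applied it to
symplectically aspherical fillings of the unit cotangent bundle of $S^3$. A twistor space is never
aspherical, and its spheres can bubble off. We deal with this by showing that the divisor is invertible
in quantum homology; a similar use of invertibility appears in Ritter's work on negative line bundles
\cite{Ri}. The symplectic geometry of twistor spaces was developed by Fine and Panov \cite{FP}, who
identified the twistor space of hyperbolic $4$-space with the small resolution of the conifold.

Our method does not determine the smooth structure of the filling in dimension four. In higher
dimensions it gives no information on the torsion in the homology.

\section{Quaternionic K\"ahler manifolds and Gromov--Witten invariants}

This section collects the known results which will be needed.

A Riemannian manifold $(X,g)$ of dimension $4n+4$ is \emph{quaternionic K\"ahler} if there is a
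parallel subbundle $Q\subset End(TX)$, locally spanned by orthogonal almost complex structures
$I_1,I_2,I_3$ with $I_1I_2=-I_2I_1=I_3$. If $n=0$, we take $Q\cong\Lambda^+$ and require in addition
that $g$ be Einstein with $W^+=0$. Up to orientation, these are the self-dual Einstein metrics. We
give $Q$ the metric $\langle\cdot,\cdot\rangle$ for which $I_1,I_2,I_3$ are orthonormal.

\medskip
{\bf Convention}.
\begin{enumerate}
\item[a)] $X$ is a compact connected quaternionic K\"ahler manifold of dimension $4n+4$, $n\ge0$,
with boundary $M$ and negative scalar curvature, normalized to be $-4(n+1)(n+3)$.
\item[b)] $\nu$ is the outward unit normal of $M$ and $SU=\nabla_U\nu$ is the shape operator. The
boundary is \emph{strictly convex} if $S$ is positive definite.
\item[c)] Homology has rational coefficients, except that the classes $\beta$ of curves are integral.
\end{enumerate}

\medskip
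Let $\pi:N\to X$ be the unit sphere bundle of $Q$. The Levi-Civita connection splits $TN$ into a
horizontal bundle $\mathcal H$ and a vertical bundle $\V$, where $\V_I=\{a\in Q\,|\,aI+Ia=0\}$.
Denoting horizontal lifts by $U^h$, set at the point $I$
\begin{equation}\label{ES}
J(U^h+a)=(IU)^h-Ia,\qquad \Omega(U^h+a,V^h+b)=g(IU,V)-\langle Ia,b\rangle .
\end{equation}
This is the almost complex structure of Eells and Salamon \cite{ES}. It differs from the integrable
one by the sign on $\V$, and it is compatible with $\Omega$. The form $\Omega$ is closed, being the
curvature form of $\V$, and
$$
[\Omega]=2\pi c_1(\V,J),\qquad c_1(\mathcal H,J)=-(n+1)c_1(\V,J),
$$
see \cite{Sa,Re,AGI} and, for $n=0$, \cite{FP}. Thus $\omega=\Omega/4\pi$ is a symplectic form for
which the fibres have area $1$, and
\begin{equation}\label{c1}
c_1(N)=-2n[\omega].
\end{equation}

A distribution $H$ on a manifold $M$ is \emph{fat} if $d\eta|_H$ is nondegenerate for every nowhere
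vanishing local $1$-form $\eta$ annihilating $H$. Equivalently, the tautological $1$-form defines a
contact structure on the sphere bundle $\Z(H)$ of the annihilator of $H$ \cite{Mo,FPZ}. The
distribution of a QC structure is fat, and $\Z(H)$ is its twistor space with the contact form of
\cite{DIM}. If $H=0$, then $\Z(H)$ is the unit cotangent bundle, which for $\dim M=3$ is LeBrun's
twistor space \cite{LeB2}. Two fat distributions are called \emph{homotopic} if they are joined by
a path of fat distributions. If $M$ is closed, Gray's theorem shows that the corresponding manifolds
$\Z(H)$ are then contactomorphic, as noted in \cite{FPZ}.

Now let $(Y,\omega)$ be a closed connected symplectic manifold of dimension $2m$ and $J$ a compatible
almost complex structure. The space $\Mbar_r(\beta)$ of stable $J$-holomorphic maps of genus zero in
the class $\beta$, with $r$ marked points, is compact. It carries a virtual fundamental class, which
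is a linear functional on its rational \v Cech cohomology in degree $2(m-3+c_1(\beta)+r)$. The
Gromov--Witten invariant $\langle x_1,\dots,x_r\rangle_\beta$ of classes $x_i\in H_*(Y)$ is the value
of this functional on $\prod \ev_i^*\PD(x_i)$. It does not depend on $J$. We shall use the following
properties \cite{FO,LT,Pa,HS,Hir}; see \cite{MS} for the semipositive case, which includes $m=3$.

\begin{enumerate}
\item[(G1)] Represent the $x_i$ by submanifolds. Suppose that there are finitely many stable maps
sending the marked points to these submanifolds, that they are embedded and regular, and that the
evaluation map is transverse to the constraints at each of them. Then the invariant is their number,
counted with signs. In particular, it vanishes if there is no such map.
\item[(G2)] If $D\in H_{2m-2}(Y)$ and $\beta\ne0$, then
$\langle D,x,y\rangle_\beta=(D\cdot\beta)\langle x,y\rangle_\beta$.
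\item[(G3)] Let $\Lambda$ be the field of series $\sum c_iT^{\lambda_i}$ with $c_i\in\Q$,
$\lambda_i\in\R$ and $\lambda_i\to\infty$. The product on $H_*(Y)\otimes\Lambda$ given by
$$
x*y=\sum_\beta (x*y)_\beta\,T^{\omega(\beta)},\qquad (x*y)_\beta\cdot z=\langle x,y,z\rangle_\beta,
$$
is associative and graded commutative, with unit $[Y]$. The term $(x*y)_0$ is the intersection
product, and $(x*y)_\beta$ has degree $\deg x+\deg y-2m+2c_1(\beta)$.
\end{enumerate}

Denote by $v(x)$ the least exponent of $T$ occurring in $x$, with $v(0)=\infty$. Holomorphic curves
have nonnegative area, therefore
\begin{equation}\label{val}
v(x*y)\ge v(x)+v(y).
\end{equation}

\section{The twistor space of a convex boundary}

Set $\Z=\partial N=\pi^{-1}(M)$. Consider the local $1$-forms $\eta_s=g(I_s\nu,\cdot)$ on $M$, and
let $H$ be their common kernel. It is a $Q$-invariant distribution of rank $4n$. As in \cite{DIM},
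for $I=\sum x_sI_s\in\Z$ we put
$$
\eta^{\Z}_I=\sum_{s=1}^3x_s\,\pi^*\eta_s=g(I\nu,\pi_*\,\cdot\,),\qquad \mathcal D=\ker\eta^{\Z}.
$$
The map $I\mapsto g(I\nu,\cdot)$ identifies $\Z$ with $\Z(H)$ and $\eta^{\Z}$ with the tautological
form. We have
$$
\mathcal D_I=H^h\oplus W_I^h\oplus\V_I,\qquad W_I=\{a\nu\,|\,a\in\V_I\}.
$$
The space $H\oplus W_I$ is the orthogonal complement of $\nu$ and $I\nu$, so $\mathcal D$ is
$J$-invariant. Note also that $\eta^{\Z}$ is the restriction of $\imath_{\nu^h}\Omega$ to $\Z$.

The next lemma is the counterpart of \cite[Lemma 3.2]{DIM} for a hypersurface.

\begin{lemma}\label{deta}
Let $I\in\Z$, $U,V\in T_{\pi(I)}M$ and $a,b\in\V_I$. Then
$$
d\eta^{\Z}(U^h,V^h)=g(ISU,V)-g(ISV,U),\quad d\eta^{\Z}(a,U^h)=g(a\nu,U),\quad d\eta^{\Z}(a,b)=0.
$$
\end{lemma}

\begin{proof}
Choose the frame $I_1,I_2,I_3$ with $\nabla I_s=0$ at $p=\pi(I)$. Then $dx_s(U^h)=0$ and
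$dx_s(a)=\langle a,I_s\rangle$ at $I$, while
$$
d\eta_s(U,V)=g(I_s\nabla_U\nu,V)-g(I_s\nabla_V\nu,U)
$$
at $p$. Substitute this in $d\eta^{\Z}=\sum dx_s\wedge\pi^*\eta_s+\sum x_s\,\pi^*d\eta_s$.
\end{proof}

\begin{cor}\label{weak}
If $M$ is strictly convex, then $H$ is fat and $\eta^{\Z}$ is a contact form. Moreover,
$\omega+t\,d\eta^{\Z}$ is nondegenerate on $\mathcal D$ for every $t\ge0$.
\end{cor}

\begin{proof}
Let $E=U^h+a\in\mathcal D_I$. In $d\eta^{\Z}(E,JE)$ the two mixed terms are $g(a\nu,IU)$ and
$g(Ia\nu,U)$, and they cancel. Hence
\begin{equation}\label{levi}
d\eta^{\Z}(E,JE)=g(SU,U)+g(SIU,IU)\ge0 .
\end{equation}
Since $\omega(E,JE)>0$ for $E\neq 0$, the last assertion follows. Taking $U\in H$ and $a=0$ in
\eqref{levi}, we see that $d\eta^{\Z}$ is nondegenerate on $H^h$. Thus $H$ is fat.

Suppose that $E$ lies in the kernel of $d\eta^{\Z}|_{\mathcal D}$. Pairing $E$ with $\V_I$, we get
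$U\in H$. Pairing it with $H^h$, we get $U=0$. Finally, pairing it with $W_I^h$, we get $a=0$.
\end{proof}

In the terminology of \cite{MNW}, $(N,\omega)$ is a weak filling of $(\Z,\mathcal D)$.

The standard model is the unit sphere in $\mathbb H^{n+1}$, with $Q$ acting by left multiplication.
Its twistor space and contact form are
$$
\Z_0=S^{4n+3}\times S^2,\qquad \eta_0=\langle xq,dq\rangle ,
$$
where $q\in S^{4n+3}$ and $x$ is a unit imaginary quaternion. We shall say that $\Z$ is
\emph{standard} if $(\Z,\mathcal D)$ is contactomorphic to $(\Z_0,\ker\eta_0)$. The map
$x\mapsto-x$ reverses the sign of $\eta_0$, so the contactomorphism may be assumed to preserve the
coorientations. By Section 2, $\Z$ is standard if $M$ is a strictly convex sphere and $H$ is homotopic
to the standard QC distribution. For $n=0$ we have $H=0$, so $\Z$ is standard as soon as $M$ is
diffeomorphic to $S^3$.

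By \cite{DIM}, the Reeb flow of $\eta_0$ preserves the twistor CR structure. We need its orbit space
explicitly.

\medskip
\noindent{\bf Notation}. Put $D=\CP^{2n+1}\times\CP^1$. Let $A_1$ and $A_2$ be the classes of lines
in the first and in the second factor. Let $\omega_1,\omega_2$ be the Fubini--Study forms of the
factors, normalized by $\omega_i(A_i)=1$.

\begin{lemma}\label{model}
There is a principal circle bundle $p:\Z_0\to D$ for which $\alpha_0=\eta_0/2\pi$ is a connection
form, with Reeb orbits of period $1$ and $d\alpha_0=p^*(\omega_1+\omega_2)$.
\end{lemma}

\begin{proof}
Define $F:S^{4n+3}\times Sp(1)\to\Z_0$ by $F(z,u)=(\bar uz,\bar uiu)$. This map is onto, and its
fibres are the orbits of the action $(z,u)\mapsto(e^{i\theta}z,e^{i\theta}u)$. We compute
$$
F^*\eta_0=\langle\bar uiz,\ \bar u\,dz+d\bar u\,z\rangle
=\langle iz,dz\rangle+\langle i,u\,d\bar u\rangle=\langle iz,dz\rangle-\langle iu,du\rangle .
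$$
Give $\mathbb H^{n+1}$ the complex structure $z\mapsto iz$ and $\mathbb H$ the complex structure
$u\mapsto-iu$. Then $F^*\eta_0$ is the sum of the standard contact forms of the two spheres, and the
circle acts on them with weights $1$ and $-1$. So $(z,u)\mapsto z\otimes u$ identifies $\Z_0$ with
the unit circle bundle of $\mathcal O(-1,-1)$, endowed with its standard connection.
\end{proof}

\begin{lemma}\label{cap}
Suppose that $M$ is strictly convex and $\Z$ is standard. Then $(N,\omega)$ embeds in a closed
symplectic manifold $(Y,\omega)$ of the same dimension, with the following properties.
\begin{enumerate}
\item[(i)] $Y$ is the union of $N$ and a disc bundle over $D$, glued along $\Z$.
\item[(ii)] For some compatible almost complex structure on $Y$, a neighbourhood of $D$ is
biholomorphic to a neighbourhood of the zero section of $\mathcal O(1,1)$.
\item[(iii)] If $n=0$, then $\omega(A_2)>\omega(A_1)$.
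\item[(iv)] Set $\ell=\omega(A_1)>0$. Then, for every class $\beta$,
\begin{equation}\label{rel}
c_1(\beta)+2n\,\omega(\beta)=(2n+3+2n\ell)\,D\cdot\beta .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $\Z$ with $\Z_0$, so that $\alpha_0$ is a positive multiple of $\eta^{\Z}$, and let $\sigma$
be the restriction of $\omega$ to $\Z$. The space $H^2(\Z;\R)$ is spanned by $[p^*\omega_2]$. Hence
$$
\kappa\,p^*\omega_2-\sigma=d\gamma
$$
for a real number $\kappa$ and a $1$-form $\gamma$. We have $\kappa\ne0$, since $\Z$ contains fibres
of $\pi$ and these have positive area. If $n=0$, we may interchange the two factors of $D$. As
$[p^*\omega_1]=-[p^*\omega_2]$, we may then assume that $\kappa>0$.

We extend $\omega$ over a collar as in \cite[Section 2]{MNW}. Let $\chi$ be a smooth function equal
to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $R>0$, consider on $[0,\infty)\times\Z$ the
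closed form
$$
\omega'=\sigma+d\big(t\alpha_0+\chi(t/R)\gamma\big).
$$
Its top exterior power is a constant multiple of
$$
dt\wedge\big(\alpha_0+R^{-1}\chi'\gamma\big)\wedge\big(\sigma+t\,d\alpha_0+\chi\,d\gamma\big)^{2n+2}.
$$
For $t\le R$ this does not vanish, by Corollary~\ref{weak}. For $t\ge R$ it equals
$t^{2n+2}\,dt\wedge\big(\alpha_0\wedge d\alpha_0^{2n+2}+O(1/R)\big)$. So $\omega'$ is symplectic if
$R$ is large. The forms $\omega$ and $\omega'$ have the same restriction to $\Z$, and
$\imath_{\nu^h}\omega$ and $\imath_{\partial_t}\omega'$ restrict to positive multiples of each other.
By the neighbourhood theorem for hypersurfaces, they glue to a symplectic form on
$N\cup([0,\infty)\times\Z)$.

For $t\ge2R$ we have $\omega'=\kappa\,p^*\omega_2+d(t\alpha_0)$. The Reeb flow of $\alpha_0$ is then a
free Hamiltonian circle action with moment map $t$. Let $Y$ be the symplectic cut \cite{Le} at a level
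$t=\ell>2R+|\kappa|$. It is obtained from $\{t\le\ell\}$ by collapsing the Reeb orbits in the boundary,
so (i) holds. The form induced on $D$ is $\ell\omega_1+(\ell+\kappa)\omega_2$, which gives (iii).

A neighbourhood of $D$ is a disc bundle in $\mathcal O(1,1)$, with $\ell-t=|w|^2$ for the standard
Hermitian norm. There the symplectic form is
$$
\ell\omega_1+(\ell+\kappa)\omega_2+\tfrac{i}{2\pi}\partial\bar\partial|w|^2 ,
$$
which is K\"ahler. We extend this complex structure to a compatible almost complex structure on $Y$
and obtain (ii).

By \eqref{c1}, the class $c_1(Y)+2n[\omega]$ vanishes on $N$, which is a deformation retract of
$Y\setminus D$. It is therefore a multiple of $\PD(D)$. The factor is found by evaluation on $A_1$,
since $c_1(A_1)=2n+3$ and $D\cdot A_1=1$.
\end{proof}

\section{Topology of the fillings}

Until Theorem~\ref{main} we keep the assumptions of Lemma~\ref{cap}, and all stable maps are
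holomorphic for the almost complex structure in (ii). By a \emph{line} we mean a holomorphic curve
in $D$ of class $A_1$ or $A_2$ in $H_2(D)$.

\begin{lemma}\label{pos}
Let $u$ be a stable map of genus zero in a class $\beta$. Then $D\cdot\beta\ge0$. If
$D\cdot\beta=1$, then $u^{-1}(D)$ is connected and one of the following holds:
\begin{enumerate}
\item[(a)] the image of $u$ meets $D$ in a single point;
\item[(b)] $u$ has only one nonconstant component, and it maps isomorphically onto a line.
\end{enumerate}
\end{lemma}

\begin{proof}
A nonconstant component which is not contained in $D$ meets it at finitely many points, with positive
multiplicities. A nonconstant component in $D$ has positive intersection number with $D$, because
$\mathcal O(1,1)$ is ample. This proves that $D\cdot\beta\geq0$.

If $D\cdot\beta=1$, then exactly one nonconstant component $u_0$ meets $D$. Suppose that $u_0$ is not
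contained in $D$. Then it meets $D$ at one point of its domain. Every constant component with value
in $D$ is joined to this point through constant components, and we get (a). If $u_0$ is contained in
$D$, it has degree one and so parametrizes a line. Any other nonconstant component would be disjoint
from $D$, which is impossible since the domain is connected. This is (b). In both cases $u^{-1}(D)$
is connected.
\end{proof}

\begin{lemma}\label{count}
Let $D\cdot\beta=1$. Then $\langle A_2,\pt\rangle_\beta$ equals $1$ if $\beta=A_1$, and $0$
otherwise. The invariant $\langle A_1,\pt\rangle_\beta$ equals $1$ if $n=0$ and $\beta=A_2$, and $0$
otherwise.
\end{lemma}

\begin{proof}
Represent $A_2$ by $L_2=\{z\}\times\CP^1$, and take the point $y=(z',w')\in D$ with $z'\ne z$. A
stable map in the class $\beta$ meeting $L_2$ and $y$ passes through two different points of $D$. By
Lemma~\ref{pos} it is a line. The two marked points have different images, so by stability there are
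no constant components. The only line through $y$ which meets $L_2$ is the line $L$ joining $(z,w')$
and $(z',w')$, and it has class $A_1$.

The normal bundle of $L$ in $Y$ is $\mathcal O(1)^{2n+1}\oplus\mathcal O$, the trivial summand being
tangent to the second factor of $D$. Hence $L$ is regular. Sections of $\mathcal O(1)$ take arbitrary
values at two points. Sections of $\mathcal O$ take an arbitrary value at $y$, and this summand is
tangent to $L_2$ at $(z,w')$. Therefore the evaluation map is transverse to $L_2\times\{y\}$. All the
data are holomorphic, so the sign is positive. The first assertion now follows from (G1).

If $n=0$, the second assertion follows by interchanging the factors. If $n\ge1$, represent $A_1$ by
$L_1\times\{w\}$, where $L_1$ is a line in $\CP^{2n+1}$, and take $y=(z',w')$ with $z'\notin L_1$ and
$w'\ne w$. No line through $y$ meets $L_1\times\{w\}$. By Lemma~\ref{pos} and (G1), the invariant
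vanishes.
\end{proof}

\begin{lemma}\label{pi1}
The manifold $Y$ is simply connected.
\end{lemma}

\begin{proof}
Suppose that the universal covering $\widetilde Y\to Y$ is nontrivial. Since $D$ is simply connected,
its preimage has at least two components $D_1,D_2$, each projecting diffeomorphically onto $D$. Let
$L_2$ be as in the preceding proof, and put
$$
K=\ev_1^{-1}(L_2)\subset\Mbar_2(A_1).
$$
The domain of a stable map $u\in K$ is simply connected. So $u$ has a unique lift $\tilde u$ which
sends the first marked point to $D_1$, and the value of $\tilde u$ at the second marked point depends
continuously on $u$. By Lemma~\ref{pos}, $\tilde u$ maps the whole of $u^{-1}(D)$ to $D_1$. Hence its
image does not meet $D_2$.

It follows that $\ev_2|_K$ factors through $\widetilde Y$ with a point removed. This is a connected
noncompact manifold, so its cohomology vanishes in the top degree. Thus $\ev_2^*\PD(\pt)$ vanishes on
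$K$ and, by the continuity of \v Cech cohomology, on an open neighbourhood of $K$. The class
$\ev_1^*\PD(A_2)$ vanishes on the complement of $K$. These two open sets cover $\Mbar_2(A_1)$, so the
product of the two classes is zero. Then $\langle A_2,\pt\rangle_{A_1}=0$, contrary to
Lemma~\ref{count}.
\end{proof}

\begin{lemma}\label{hom}
The map $H_j(N)\to H_j(Y)$ is zero for every $j\ge3$.
\end{lemma}

\begin{proof}
Let $e\in H_j(Y)$, $j\ge2$, be a class whose intersection product with $D$ vanishes. Suppose that
$(D*e)_\beta\ne0$ and put $k=D\cdot\beta$. Then $\beta\ne0$, so (G2) and Lemma~\ref{pos} give
$k\ge1$. The degree $j-2+2c_1(\beta)$ of $(D*e)_\beta$ is at most $4n+6$, hence
\begin{equation}\label{bound}
c_1(\beta)\le2n+3\ \text{ if } j=2,\qquad c_1(\beta)\le2n+2\ \text{ if } j\ge3 .
\end{equation}
If $j=2$, $k=1$ and $c_1(\beta)=2n+3$, then (G2) yields
\begin{equation}\label{top}
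(D*e)_\beta=\langle e,\pt\rangle_\beta\,[Y].
\end{equation}
We also write \eqref{rel} in the form
\begin{equation}\label{rel2}
2n\big(\omega(\beta)-k\ell\big)=(2n+3)k-c_1(\beta).
\end{equation}

First, let $j\ge3$. By \eqref{bound}, the right-hand side of \eqref{rel2} is positive. This is
impossible for $n=0$, and it gives $\omega(\beta)>\ell$ for $n\ge1$. In both cases
\begin{equation}\label{big}
v(D*e)>\ell .
\end{equation}

Next, take $e=C=A_2-A_1$, which satisfies $D\cdot C=0$. If $n=0$, then \eqref{rel2} and \eqref{bound}
force $k=1$ and $c_1(\beta)=3$. By \eqref{top} and Lemma~\ref{count},
$$
D*C=\big(T^{\omega(A_1)}-T^{\omega(A_2)}\big)[Y],
$$
where $\omega(A_2)>\omega(A_1)=\ell$ by Lemma~\ref{cap}. If $n\ge1$, then \eqref{rel2} and
\eqref{bound} give $\omega(\beta)\ge\ell$, with equality only when $k=1$ and $c_1(\beta)=2n+3$. By
\eqref{top} and Lemma~\ref{count}, the coefficient of $T^\ell$ in $D*C$ is $[Y]$. So, for every $n$,
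\begin{equation}\label{unit}
D*C=T^\ell[Y]+r,\qquad v(r)>\ell .
\end{equation}

Finally, let $e$ be the image of a class in $H_j(N)$, $j\ge3$. Its intersection product with $D$ is
zero, as $N$ is disjoint from $D$. By \eqref{unit} and (G3),
$$
T^\ell e=C*(D*e)-r*e .
$$
According to \eqref{val}, \eqref{big} and \eqref{unit}, only exponents greater than $\ell$ occur on
the right. Therefore $e=0$.
\end{proof}

\begin{thrm}\label{main}
Let $X$ be a compact connected quaternionic K\"ahler manifold of dimension $4n+4$, $n\ge0$, with
negative scalar curvature and strictly convex boundary. Suppose that the twistor space of the boundary
is standard. Then $X$ is simply connected and $H_k(X;\Q)=0$ for all $k\ge1$.

In particular, a compact connected self-dual Einstein $4$-manifold with negative scalar curvature and
strictly convex boundary diffeomorphic to $S^3$ is homeomorphic to the closed ball.
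\end{thrm}

\begin{proof}
The manifold $\Z$ and the disc bundle in Lemma~\ref{cap}(i) are simply connected. By van Kampen's
theorem and Lemma~\ref{pi1},
$$
\pi_1(X)\cong\pi_1(N)\cong\pi_1(Y)=1 .
$$

Let $x\in H_k(X)$, $k\ge1$, and let $e\in H_{k+2}(N)$ be its image under the transfer map of the
oriented $2$-sphere bundle $\pi$. The fibres have area $1$, so
\begin{equation}\label{transfer}
x=\pi_*([\omega]\cap e).
\end{equation}
By Lemma~\ref{hom} and the Mayer--Vietoris sequence, $e$ comes from a class $e'\in H_{k+2}(\Z)$. Since
$\Z$ is diffeomorphic to $S^{4n+3}\times S^2$, we have $e'=0$ unless $k+2$ is $4n+5$ or $4n+3$. In the
first case $e'$ is a multiple of $[\partial N]$, and $e=0$. In the second case $[\omega]\cap e'$ lies
in $H_{4n+1}(\Z)=0$. So \eqref{transfer} always gives $x=0$.

Now let $n=0$ and $M\cong S^3$. As we have seen in Section 3, $\Z$ is standard. The closed manifold
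$X\cup B^4$ is simply connected and has $b_2=0$, hence it is a homotopy sphere. By Freedman's theorem
\cite{Fr} it is homeomorphic to $S^4$, and $X$ is homeomorphic to the closed ball by the generalized
Schoenflies theorem.
\end{proof}

We now pass to complete metrics.

\begin{thrm}\label{PE}
Let $\overline X$ be a compact connected oriented $4$-manifold with boundary diffeomorphic to $S^3$.
Suppose that its interior carries a Poincar\'e--Einstein metric $g$, with $\rho^2g$ of class $C^2$ on
$\overline X$, such that $W^+=0$ or $W^-=0$. Then $\overline X$ is homeomorphic to the closed ball.
\end{thrm}

\begin{proof}
Reversing the orientation if necessary, we may assume that $W^+=0$. Put $\bar g=\rho^2g$. The shape
operators of the hypersurface $\{\rho=\varepsilon\}$ with respect to $g$ and $\bar g$ are related by
$$
S=|d\rho|_{\bar g}\,Id+\varepsilon\bar S .
$$
As $\varepsilon\to0$, the operator $\bar S$ stays bounded and $|d\rho|_{\bar g}$ stays bounded away
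from zero. So for small $\varepsilon$ the domain $\{\rho\ge\varepsilon\}$ has strictly convex boundary.
It is diffeomorphic to $\overline X$, and Theorem~\ref{main} applies.
\end{proof}

\begin{cor}\label{eta}
Let $c$ be a conformal class on $S^3$ with vanishing $\eta$-invariant, for example one preserved by an
orientation-reversing diffeomorphism. If $c$ is not conformally flat, then it is not the conformal
infinity of a smoothly compactifiable self-dual Poincar\'e--Einstein metric on any $4$-manifold.
\end{cor}

\begin{proof}
For such a metric, the signature formula \cite{Hi2} expresses $\int(|W^+|^2-|W^-|^2)$ as a linear
combination of the signature of $\overline X$ and the $\eta$-invariant of $c$. The signature vanishes
by Theorem~\ref{PE}. One half of the Weyl tensor is zero, hence so is the other. Then $g$ is complete,
hyperbolic and defined on a simply connected manifold, and $c$ is the round class.
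\end{proof}

Finally, let $n\ge1$ and let $(M,H_\infty)$ be a closed QC manifold. Choose a compatible metric $g_H$
on $H_\infty$ and local forms $\eta_s$ with $d\eta_s|_{H_\infty}=2g_H(I_s\cdot,\cdot)$. Let
$\xi_1,\xi_2,\xi_3$ be the dual frame of a complement of $H_\infty$. On $M\times(0,\infty)$ consider
the metric
$$
g_0=dr^2+e^{2r}g_H+e^{4r}(\eta_1^2+\eta_2^2+\eta_3^2)
$$
and the almost quaternionic structure $Q_0$ which extends that of $H_\infty$ by
$I_s\partial_r=e^{-2r}\xi_s$. We call a connected quaternionic K\"ahler manifold $(X^\circ,g,Q)$ of
negative scalar curvature a \emph{filling} of $(M,H_\infty)$ if the complement of a compact set is
identified with $M\times(0,\infty)$ and, after a constant rescaling of $g$, the pair $(g,Q)$ converges
to $(g_0,Q_0)$ as $r\to\infty$ in the $C^1$ norm defined by $g_0$ (cf.\ \cite{Biq1}).

\begin{thrm}\label{AQH}
Let $H_\infty$ be a QC structure on $S^{4n+3}$, $n\ge1$, which is homotopic to the standard one
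through fat distributions. Then every quaternionic K\"ahler filling of $H_\infty$ is simply connected
and has the rational homology of a point.
\end{thrm}

\begin{proof}
For $g_0$, the level sets of $r$ have principal curvatures $1$ and $2$. By the $C^1$ convergence,
$M\times\{r\}$ is strictly convex for $g$ when $r$ is large. Its distribution $H_r=(Q\nu)^\perp\cap TM$
is the graph of a bundle map $\varphi_r:H_\infty\to H_\infty^\perp$ whose $C^1$ norm with respect to
$g_0$ tends to zero.

The $g_0$-orthonormal frames obtained by rescaling fixed local frames of $H_\infty$ and the vectors
$\xi_s$ have bounded Lie brackets. In these frames the bracket
$\Lambda^2H_\infty\to TM/H_\infty$ does not depend on $r$. The bracket of the graph of $t\varphi_r$
differs from it by $o(1)$, uniformly for $0\le t\le1$. So for large $r$ all these graphs are fat, and
$H_r$ is homotopic to $H_\infty$. Hence the twistor space of $M\times\{r\}$ is standard. It remains
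to apply Theorem~\ref{main} to the compact domain bounded by $M\times\{r\}$, which is a deformation
retract of $X^\circ$.
\end{proof}

\end{document}
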